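\documentclass[reqno, a4paper, 11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\numberwithin{equation}{section}

\newcommand{\ma}{\mathbf}
\newcommand{\x}{\ma{x}}
\newcommand{\y}{\ma{y}}
\newcommand{\z}{\ma{z}}
\newcommand{\e}{\ma{e}}
\newcommand{\w}{\ma{w}}
\newcommand{\uu}{\ma{u}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bfP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ov}{\overline}
\newcommand{\kb}{\overline{k}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\la}{\lambda}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem*{con}{Conjecture}
\theoremstyle{definition}
\newtheorem*{notat}{Notation}

\begin{document}

\title[Singular intersections of quadrics and cubics]
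{Rational points on singular intersections of quadrics and cubics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $X\subset\bfP^{n-1}$ be a geometrically integral variety over a
number field, defined by $r$ equations of degree at most $3$ and having
arbitrary singularities. We show that the smooth locus of $X$ satisfies
the Hasse principle and weak approximation, unless $X$ lies on a
hypersurface whose equation involves only $O(r^7)$ variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field and let $F_1,\ldots,F_r\in k[x_1,\ldots,x_n]$
be forms of degree at most $3$. Let $X\subset\bfP^{n-1}$ be a
geometrically integral component of their common zero locus. This paper
concerns the rational points on the smooth locus $X_{\sm}$, when nothing
is assumed about the singularities of $X$. We will say that a smooth,
geometrically integral variety $Z$ satisfies \emph{weak approximation}
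if $Z(k)$ is dense in $\prod_v Z(k_v)$, the product being over all
places of $k$. With this convention weak approximation includes the
Hasse principle. The background to our work is the following conjecture
of Colliot-Th\'el\`ene \cite{CT}.

\begin{con}
The rational points of a smooth, proper and geometrically rationally
connected variety over $k$ are dense in its Brauer--Manin set.
\end{con}

When $n$ is large in terms of $r$ one expects $X_{\sm}$ to satisfy weak
approximation in all but degenerate cases, and the problem is to decide
what ``degenerate'' should mean. Define the \emph{rank} $\rk G$ of a
form $G$ to be the codimension of the affine variety $\nabla G=\ma{0}$.
The circle method applies when every non-trivial linear combination of
the quadratic forms $F_i$, and likewise of the cubic ones, has large
rank. This is the outcome of work by Birch \cite{birch}, Schmidt
\cite{schmidt}, Skinner \cite{skinner}, Browning and Heath-Brown
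\cite{BHB}, and Frei and Madritsch \cite{FM}. Sharper results for
particular degrees, such as \cite{BDH, molla, NV, RM}, also rest on
smoothness or on conditions of rank. Dietmann and Wooley \cite{DW} have
recently proved that any $r$ rational cubic forms in more than $30r^2$
variables have a common non-trivial rational zero. They remove forms of
small rank by passing to a linear subspace, and so the zero that they
produce need not be a smooth point.

Much less is known about $X_{\sm}$ in the absence of a rank condition.
A single quadric is classical. Non-conical intersections of two quadrics
in at least $9$ variables were handled by Colliot-Th\'el\`ene, Sansuc and
Swinnerton-Dyer \cite{CTSSD}. The result closest to ours is that of
Swarbrick Jones \cite{SJ}, who established weak approximation on the
smooth locus of any geometrically integral, non-conical cubic
hypersurface in at least $19$ variables. We know of no corresponding
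result for a cubic equation accompanied by a second non-linear equation.

For systems it is not enough to exclude cones. Take $k=\Q$ and
\begin{equation}\label{eq:CG}
F_1=5x_1^3+9x_2^3+10x_3^3+12x_4^3,\quad F_2=x_1^2+Q(x_5,\ldots,x_n),
\end{equation}
with $Q$ a non-singular isotropic quadratic form and $n$ large. By
Cassels and Guy \cite{CG}, the resulting variety has smooth points
everywhere locally, but no smooth rational point. Here one equation
involves only four variables. Let us say that a form \emph{can be
written in $m$ variables} if it is a polynomial in $m$ linear forms over
$k$. Our main result shows that equations of this kind are the only
source of trouble.

\begin{thm}\label{t:main}
Let $X\subset\bfP^{n-1}$ be a geometrically integral component of the
zero locus of $r$ forms of degree at most $3$ over $k$. Assume that no
non-zero form vanishing on $X$ can be written in $3500r^7$ variables.
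Then $X_{\sm}$ satisfies weak approximation, and it has points over
every non-real completion of $k$. In particular, $X(k)$ is Zariski dense
if $k$ is totally imaginary or if $X$ has odd degree.
\end{thm}

The hypothesis says that every linear projection of $X$ to
$\bfP^{m-1}$, with $m\leq 3500r^7$, is dominant. It puts no lower bound
on the ranks of the $F_i$, and $X$ need not be a complete intersection.
For example, one may take $F_i=x_1Q_i+x_2Q_i'$, where the $2r$ quadratic
forms $Q_i,Q_i'$ are non-singular in large disjoint sets of further
variables, and let $X$ be the component that does not lie in
$x_1=x_2=0$. Every linear combination of these forms has rank at most $4$.

The restriction on the degree cannot be relaxed, even when $r=1$. With
$Q$ non-singular and isotropic, the quartic hypersurface
$$
x_1^4-17x_2^4=2Q(x_3,\ldots,x_n)^2
$$
satisfies no equation in fewer than $n$ variables, and its smooth locus
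inherits the failure of the Hasse principle on the curve of Lind and
Reichardt. On the other hand, there is no reason to think that the
exponent $7$ is best possible, and we have made no effort over the
constant.

For two equations we can list the possible exceptions.

\begin{thm}\label{t:two}
Let $n>450000$, and let $X\subset\bfP^{n-1}$ be a geometrically integral
complete intersection $F_1=F_2=0$ over $k$ which is not a cone.
\begin{enumerate}
\item[(i)] Suppose that $F_1$ is cubic and $F_2$ is quadratic. Then
$X_{\sm}$ satisfies weak approximation, unless $F_1-LF_2$ can be written
in $18$ variables for some linear form $L$.
\item[(ii)] Suppose that $F_1$ and $F_2$ are cubic. Then $X_{\sm}$
satisfies weak approximation, unless some non-zero form in their pencil
can be written in $18$ variables, or
\begin{equation}\label{eq:exc}
F_1=L_1Q+D_1,\quad F_2=L_2Q+D_2,
\end{equation}
where $Q$ is a quadratic form and $L_1,L_2,D_1,D_2$ are forms in a
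common set of $450000$ variables.
\end{enumerate}
\end{thm}

The example \eqref{eq:CG} belongs to the exceptional family in (i). In
\eqref{eq:exc} one can arrange for $X$ to dominate a smooth plane
quartic $L_2D_1=L_1D_2$, in which case $X(k)$ is not Zariski dense, by
Faltings' theorem.

Both theorems come from a statement that is valid for every $X$. We will
construct a linear projection, to a space of dimension $O(r^7)$, such
that the closure of the rational points on $X$ is determined by the
closure of the rational points on the image. The fibres are sections of
$X$ by parallel affine subspaces. They are defined by inhomogeneous
polynomials, to which the circle method applies as soon as the leading
forms have large rank. Affine sections are used to improve the leading
form of a single cubic in \cite{browning}, and a cubic form of small
rank is fibred into quadrics in \cite{SJ}.

The difficulty with a system is that a section which disposes of one
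form of small rank may lower the ranks of the others, and it also
creates new quadratic forms. Treating all of these in turn, in the manner
of Schmidt \cite{schmidt} or of Ananyan and Hochster \cite{AH}, would
multiply the codimension at each of up to $r$ steps. We obtain a
polynomial bound by exploiting the fact that $X$ has codimension at most
$r$. This means that only $O(r^3)$ of the new quadratic forms ever
require attention.

\begin{notat}
We fix an algebraic closure $\kb$ of $k$, and write $\ov{V}=V\otimes\kb$
for any $k$-vector space $V$. The ring of integers of $k$ is $\OO$, and
its completion at a finite place $v$ is $\OO_v$. The affine cone over
$X$ is $\widehat X\subset\A^n$. For a form $C$ and a vector $\e$ we put
$\partial_\e C=\e.\nabla C$. The leading form of a polynomial is its
homogeneous part of highest degree. Ranks are computed over $\kb$.
Throughout the paper we set
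$$
T:=100r^4.
$$
\end{notat}

\section{Preliminaries}\label{s:prelim}

Suppose that coordinates $\x=(\y,\z)\in\A^m\times\A^N$ have been chosen
on $\A^n$. We write $\pi(\x)=\y$, and let $Y\subset\A^m$ be the Zariski
closure of $\pi(\widehat X)$. Thus $Y$ is a geometrically integral affine
cone. Most of the paper is devoted to the following result, which
requires no hypothesis on the forms vanishing on $X$.

\begin{pro}\label{p:main}
Let $X\subset \bfP^{n-1}$ be a geometrically integral component of the
zero locus of forms $F_1,\ldots,F_r$ of degree at most $3$. Then there
are linear coordinates $(\y,\z)$ over $k$, with $m\leq 3500r^7$, and
smooth dense open subsets $X^\circ\subset\widehat X$ and
$Y^\circ\subset Y$, such that $\pi$ induces a smooth morphism
$X^\circ\to Y^\circ$ with the following properties.
\begin{enumerate}
\item[(i)] For $\y\in Y^\circ(\kb)$ the fibre over $\y$ has dimension
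$N-t$, where $t$ is the dimension of the span of the polynomials
$F_i(\y,\z)\in\kb[\z]$.
\item[(ii)] For $\y\in Y^\circ(k)$ the fibre over $\y$ is geometrically
integral, satisfies weak approximation, and has points over every
non-real completion of $k$.
\end{enumerate}
\end{pro}

The proof has two ingredients. In \S\ref{s:fibres} we study affine
varieties whose equations have leading forms of large rank. In
\S\ref{s:proj} we find a projection whose general fibres are of this
kind. The two are combined in \S\ref{s:final}. In the remainder of this
section we deduce the theorems, beginning with a description of the
closure of the rational points.

\begin{lem}\label{l:closure}
A point $(\x_v)\in\prod_vX^\circ(k_v)$ lies in the closure of
$X^\circ(k)$ if and only if $(\pi(\x_v))$ lies in the closure of
$Y^\circ(k)$. In particular, if $Y_{\sm}$ satisfies weak approximation
then so does $X_{\sm}$.
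\end{lem}

\begin{proof}
One implication follows from the continuity of $\pi$. For the other, let
$S$ be a finite set of places containing the archimedean ones, and let
$\Omega_v\subset X^\circ(k_v)$ be an open neighbourhood of $\x_v$ for
each $v\in S$. Since $\pi$ is smooth, $\pi(\Omega_v)$ is open in
$Y^\circ(k_v)$. Hence there exists $\y\in Y^\circ(k)$ lying in
$\pi(\Omega_v)$ for every $v\in S$. The fibre over $\y$ has a point in
$\Omega_v$ for $v\in S$, and it has a $k_v$-point for $v\notin S$ by
part (ii) of Proposition \ref{p:main}. Weak approximation on this fibre
gives a rational point that lies in every $\Omega_v$.

By the implicit function theorem, weak approximation is a birational
invariant of smooth, geometrically integral varieties. It is also
unaffected by taking a product with affine space. Since $X^\circ$ is
birational to $X\times\A^1$, the final assertion follows.
\end{proof}

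\begin{proof}[Proof of Theorem \ref{t:main}]
The ideal of $Y$ is generated by forms in $\y$ that vanish on $X$. The
hypothesis therefore gives $Y=\A^m$, and $X_{\sm}$ satisfies weak
approximation by Lemma \ref{l:closure}. The fibre over any point of
$Y^\circ(k)$ supplies smooth points at the non-real places. If $X$ has
odd degree and $v$ is real, then a general linear space over $k_v$ of
complementary dimension meets $X$ transversally in an odd number of
smooth points, one of which is real. Thus in both of the cases mentioned
at the end of the theorem $X_{\sm}$ has points everywhere locally, and
weak approximation implies Zariski density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:two}]
We apply Proposition \ref{p:main} with $r=2$, so that $m\leq 448000$.
By Lemma \ref{l:closure} it suffices to show that $Y_{\sm}$ satisfies
weak approximation outside the stated exceptions. This is clear if
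$Y=\A^m$. If $Y$ had codimension at least $2$ then $\widehat X$ would
equal $Y\times\A^N$, by comparing dimensions, and $X$ would be a cone.
We may therefore suppose that $Y$ is defined by an absolutely irreducible
form $G\in k[\y]$. It lies in the ideal of $X$, which is $(F_1,F_2)$.
Writing $d_i=\deg F_i$, we claim that
\begin{equation}\label{eq:degG}
\deg G\leq d_1+d_2-2.
\end{equation}

Put $F_i^+=F_i(\y,\z)-F_i(\y,\ma{0})$. The fibres of $X^\circ\to Y^\circ$
have dimension $N-1$. By part (i) of Proposition \ref{p:main}, the
polynomials $F_1(\y,\z)$ and $F_2(\y,\z)$ are linearly dependent for each
$\y\in Y^\circ(\kb)$. Hence $G$ divides every $2\times2$ minor of the
matrix of coefficients of $F_1^+,F_2^+$, viewed as polynomials in $\z$.
These minors have degree at most $d_1+d_2-2$, and so \eqref{eq:degG}
holds unless they all vanish. In that case Gauss' lemma gives
$F_i^+=A_iH$, with forms $A_1,A_2\in k[\y]$ and a form $H$ involving $\z$.
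As $X$ is not a cone and $n>m+1$, the $A_i$ are not both zero and
$\deg H\geq2$. Now $A_2F_1-A_1F_2$ belongs to $k[\y]$ and vanishes on
$X$. It is non-zero, because $F_1,F_2$ are coprime and $\deg A_i<d_i$.
It is therefore a non-zero multiple of $G$ of degree $d_1+d_2-\deg H$.
This proves \eqref{eq:degG}.

If $\deg G=2$ then $Y_{\sm}$ satisfies weak approximation, by the
Hasse--Minkowski theorem and the rationality of quadrics with a smooth
point. Suppose that $\deg G=3$. Since $G$ is irreducible, it is
proportional to some $F_1-LF_2$ in case (i), and it belongs to the pencil
in case (ii). If $G$ cannot be written in $18$ variables, then $Y$ is the
product of an affine space with the affine cone over a geometrically
integral, non-conical cubic hypersurface in at least $19$ variables.
Weak approximation then follows from \cite[Theorem 1]{SJ}.

There remains the possibility that $\deg G=4$, which can only occur in
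case (ii). Here $G=L_2F_1-L_1F_2$ for linear forms $L_1,L_2$, which are
independent since $G$ is irreducible. Enlarge $\y$ by at most two
coordinates so that $L_1,L_2\in k[\y]$, and redefine $F_i^+$ accordingly.
Then $L_2F_1^+=L_1F_2^+$, whence $F_i^+=L_iQ$ for a quadratic form $Q$.
This is \eqref{eq:exc}, with $D_i=F_i(\y,\ma{0})$.
\end{proof}

\section{The fibres: the circle method}\label{s:fibres}

Let $\mathcal{L}\subset k[z_1,\ldots,z_N]$ be a vector space of
polynomials of degree at most $3$. We call $\mathcal{L}$ \emph{regular}
if every element of $\ov{\mathcal{L}}$ of degree $2$ or $3$ has a leading
form of rank greater than $T$. No condition is placed on the linear
polynomials in $\mathcal{L}$. In this section we assemble the following
result from known ingredients.

\begin{pro}\label{p:fibre}
Let $\mathcal{L}$ be regular, of dimension $t\leq r$, and suppose that
the scheme $Z\subset\A^N$ which it defines is non-empty. Then $Z$ is
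geometrically integral of dimension $N-t$. Moreover $Z_{\sm}$ satisfies
weak approximation, and has points over every non-real completion of $k$.
\end{pro}

If $\mathcal{L}$ contains no polynomial of degree $2$ or $3$ then $Z$ is
an affine space, and there is nothing to prove. We assume the contrary,
so that $N>T$. Since $Z$ is non-empty, $\mathcal{L}$ contains no non-zero
constant. Choose a basis $f_1,\ldots,f_t$ that is compatible with the
filtration by degree. Then any non-trivial combination of the $f_i$ of
degree $d$ again has degree $d$. Let $G_i(z_0,\z)$ be the homogenisation
of $f_i$, and let $Z^*\subset\bfP^N$ be the scheme $G_1=\cdots=G_t=0$.
Finally, let $\Sigma\subset\A^{N+1}$ be the cone on which
$\nabla G_1,\ldots,\nabla G_t$ are linearly dependent.

\begin{lem}\label{l:sigma}
We have $\codim\Sigma\geq T+2-r$. The scheme $Z^*$ is a geometrically
integral complete intersection of codimension $t$.
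\end{lem}

\begin{proof}
Fix a non-zero vector $(\la_1,\ldots,\la_t)\in\kb^t$ and consider the set
on which $\sum\la_i\nabla G_i$ vanishes. Let $d$ be the largest degree of
a form $G_i$ with $\la_i\neq0$, and let $G$ be the part of
$\sum\la_iG_i$ of degree $d$. If $d=1$ the set is empty. If $d\geq2$ its
points at infinity satisfy $\nabla G=\ma{0}$, and so its dimension is at
most that of the cone $\nabla G=\ma{0}$. Now $G(0,\z)$ is the leading form
of an element of $\ov{\mathcal{L}}$. Hence this cone meets $z_0=0$ in
dimension at most $N-T-1$, and itself has dimension at most $N-T$. On
letting $[\la_1,\ldots,\la_t]$ vary over $\bfP^{t-1}$ we obtain
$\dim\Sigma\leq N-T+t-1$, as required.

Every component of $Z^*$ has codimension at most $t$, while
$\codim\Sigma\geq t+2$. Thus $Z^*$ is a complete intersection of
codimension $t$ which is smooth in codimension $1$. It is therefore
geometrically normal. Being a complete intersection of positive
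dimension it is also geometrically connected, and so it is geometrically
integral.
\end{proof}

In particular $Z$ is a dense open subset of $Z^*$. For the local points
we use the induction of Leep and Schmidt \cite{LS}. We give the details,
since we need an explicit bound for mixed degrees.

\begin{lem}\label{l:local}
Let $v$ be a finite place. Any $r$ forms of degree at most $3$ over
$k_v$, in more than $96r^4$ variables, have a common non-trivial zero
over $k_v$.
\end{lem}

\begin{proof}
Let $\gamma(a,b,c)$ be the least integer such that any $a$ cubic, $b$
quadratic and $c$ linear forms in more than $\gamma(a,b,c)$ variables
have a common non-trivial zero. A cubic form in $10$ variables over $k_v$
has a non-trivial zero, by Lewis \cite{lewis}. When $a\geq1$ it is
therefore enough to find a $10$-dimensional space on which all the forms
but one cubic vanish. Suppose that such a space of dimension $j\leq9$ has
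been found. To enlarge it we need a non-zero vector in a fixed
complement, satisfying $a-1$ cubic equations, $b+j(a-1)$ quadratic
equations and $c+jb+\frac12j(j+1)(a-1)$ linear equations. Membership of
the complement imposes $j$ more linear equations. Hence
$$
\gamma(a,b,c)\leq\gamma\big(a-1,\;b+9(a-1),\;c+9b+45a\big).
$$
Since quadratic forms in $5$ variables are isotropic, the same argument
gives $\gamma(0,b,c)\leq\gamma(0,b-1,c+4b)$. It follows that
$\gamma(0,b,c)\leq c+2b(b+1)$.

Now let $a+b+c\leq r$ and remove the cubic forms one at a time. The
number of quadratic forms never exceeds $\beta=r+\frac92r(r-1)$, and the
number of linear forms never exceeds $r+r(9\beta+45r)\leq55r^3$. Since
$\beta+1\leq\frac92r^2$, we conclude that
$\gamma(a,b,c)\leq55r^3+\frac{81}{2}r^4\leq96r^4$.
\end{proof}

By Lemma \ref{l:sigma}, a general subspace of $k_v^{N+1}$ of dimension
$T+2-r$ meets $\Sigma$ only at the origin. This dimension exceeds
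$96r^4$, and so Lemma \ref{l:local} provides a smooth $k_v$-point of
$Z^*$. Such points are then Zariski dense in $Z^*$, by the implicit
function theorem. Thus $Z_{\sm}(k_v)\neq\emptyset$ for all finite $v$, and
the same is trivially true for complex $v$.

Our global input is the following consequence of the asymptotic formula
of Frei and Madritsch \cite[Theorem 1.1]{FM}, together with the positivity
of its singular series and singular integral. For $k=\Q$ it is due to
Browning and Heath-Brown \cite{BHB}.

\begin{lem}\label{l:FM}
Let $\ma{g}$ be a system of $t_2$ quadratic and $t_3$ cubic polynomials in
$s$ variables over $\OO$, with $1\leq t_2+t_3\leq r$. For each $d$ with
$t_d>0$, suppose that the locus on which the Jacobian matrix of the
leading forms of degree $d$ has rank less than $t_d$ has codimension
greater than $8r(r+1)$. Let $\mathfrak{n}\subset\OO$ be a non-zero ideal,
and let $\mathcal{B}\subset(k\otimes\R)^s$ be a box inside the cube
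$[-1,1]^{s[k:\Q]}$, in the coordinates given by a $\Z$-basis of
$\mathfrak{n}$. Assume that $\ma{g}$ has a non-singular zero in
$(\mathfrak{n}\OO_v)^s$ for every finite $v$, and that the leading forms
have a non-singular zero in the interior of $\mathcal{B}$. Then $\ma{g}$
has a zero in $\mathfrak{n}^s\cap P\mathcal{B}$ for all sufficiently large
$P$.
\end{lem}

Indeed, the numerical hypotheses of \cite{FM} are met once these
codimensions exceed each of
$$
(2t_2+8t_3)(1+t_2)+8t_3^2,\quad 4t_2+8t_3+16t_2t_3+8t_3^2,\quad 8t_2+12t_3,
$$
and all three are at most $8r(r+1)$.

We now deduce weak approximation, following Skinner \cite{skinner}. Use
the linear forms among the $G_i$ to eliminate variables. This leaves a
system $\ma{G}$ of quadratic and cubic forms on a subspace
$\A^s\subset\A^{N+1}$ of codimension at most $r$, and we may take their
coefficients to be in $\OO$. The loci in Lemma \ref{l:FM} are contained
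in $\Sigma\cap\A^s$. They therefore have codimension at least
$T+2-2r>8r(r+1)$ in $\A^s$.

Let $S$ be a finite set of places containing the archimedean ones, and
suppose that a point of $Z_{\sm}(k_v)$ is given for each $v\in S$.
Represent it by a non-singular zero $\x_v\in k_v^s$ of $\ma{G}$, scaled to
be integral when $v$ is finite. Let $\mathfrak{n}$ be a large power of the
product of the primes in $S$, and choose $\ma{a}\in\OO^s$ with
$\ma{a}\equiv\x_v \bmod{\mathfrak{n}\OO_v}$ for all finite $v\in S$. After
rescaling $(\x_v)_{v\mid\infty}$ we may take $\mathcal{B}$ to be a small box
centred at this point.

We apply Lemma \ref{l:FM} to $\ma{g}(\x)=\ma{G}(\ma{a}+\x)$. For finite
$v\in S$ the local condition holds at $\x_v-\ma{a}$. For $v\notin S$ we have
$\mathfrak{n}\OO_v=\OO_v$, and it holds because $Z_{\sm}(k_v)$ is
non-empty. Thus for large $P$ there is a zero $\ma{a}+\x$ of $\ma{G}$ with
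$\x\in\mathfrak{n}^s\cap P\mathcal{B}$. The corresponding point of
$Z^*(k)$ is as close as we please to the given point for every $v\in S$,
and in particular it lies in $Z_{\sm}$. This completes the proof of
Proposition \ref{p:fibre}.

\section{The projection: tangent spaces and descent}\label{s:proj}

We now look for a subspace $V$ such that a given space of cubic forms is
regular on most translates of $V$. It is essential that the exceptional
translates should form a set of codimension greater than $r$, since this
set must not contain $\widehat X$.

\begin{pro}\label{p:proj}
Let $W$ be a space of cubic forms on $k^n$, with $\dim W\leq r$, and let
$V_0\subset k^n$ be a subspace. Then there exist a subspace
$V\subset V_0$ with
$$
\dim V_0/V\leq33r^3T,
$$
and a closed subset $B\subset\A^n$ of codimension greater than $r$,
defined over $k$ and invariant under translation by $V$, with the
following property. For any $\e\in\kb^n\setminus B$ and $C\in\ov{W}$, the
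polynomial $\z\mapsto C(\e+\z)$ on $\ov V$ either has degree at most $1$,
or has a leading form of rank greater than $T$.
\end{pro}

We need two lemmas. The first turns small rank into vanishing on a
linear space. Its first part is contained in \cite[Lemma 2.2]{DW}, and
tangent spaces are used for similar purposes in \cite{KLP, schmidt}.

\begin{lem}\label{l:tangent}
Let $V$ be a finite-dimensional vector space over $k$.
\begin{enumerate}
\item[(i)] A cubic form of rank $\rho$ on $\ov V$ vanishes on a subspace
of $\ov V$ of codimension $\rho$.
\item[(ii)] Let $\e\mapsto q_\e$ be a linear map from $\kb^n$ to the
quadratic forms on $\ov V$, and suppose that $\{\e:\rk q_\e\leq T\}$ has
codimension $a$. Then there are subspaces $E\subset\kb^n$ of codimension
$a$, and $R\subset\ov V$ of codimension at most $T$, such that $q_\e$
vanishes on $R$ for all $\e\in E$.
\end{enumerate}
\end{lem}

\begin{proof}
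For (i), let $\Theta$ be the associated symmetric trilinear form. Take a
smooth point $\z$ on a component of the singular locus of codimension
$\rho$, with its reduced structure. Any tangent vector $\uu$ at $\z$ comes
from a formal arc $\z(s)=\z+s\uu+s^2\w+\cdots$ in this component. The
coefficients of $s$ and $s^2$ in the identity
$\Theta(\z(s),\z(s),\cdot)=0$ give
$$
\Theta(\z,\uu,\cdot)=0,\quad \Theta(\uu,\uu,\cdot)+2\Theta(\z,\w,\cdot)=0.
$$
Hence $\Theta(\uu,\uu,\uu)=-2\Theta(\z,\uu,\w)=0$, so that the form vanishes
on the tangent space.

For (ii), take a component of codimension $a$ and let $\rho\leq T$ be the
largest rank attained on it. Choose a smooth point $\e$ of this component
with $\rk q_\e=\rho$. Let $E$ be the tangent space at $\e$, and let $R$ be
the radical of $q_\e$. We may suppose that $q_\e=z_1^2+\cdots+z_\rho^2$.
For $\uu\in E$, every minor of size $\rho+1$ in the matrix of
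$q_\e+sq_\uu$ is divisible by $s^2$. If $i,j>\rho$, the minor with rows
$1,\ldots,\rho,i$ and columns $1,\ldots,\rho,j$ is congruent modulo $s^2$
to $s$ times the $(i,j)$ entry of $q_\uu$. Thus $q_\uu$ vanishes on $R$.
\end{proof}

These subspaces are defined over $\kb$, and we must replace them by
subspaces over $k$. Kazhdan and Polishchuk \cite[Theorem A]{KP}, building
on work of Derksen \cite{derksen}, have proved the following statement.
\begin{quote}
If a form of degree $d\geq 2$ over $k$ vanishes on a $\kb$-subspace of
codimension $c$, then it vanishes on a $k$-subspace of codimension at
most $dc$.
\end{quote}
We will also need a version for two sets of variables, in which the two
codimensions have very different sizes and are controlled separately.

\begin{lem}\label{l:descent}
Let $\Phi(\e,\z)$ be a form on $k^n\times V$ that is linear in $\e$ and
quadratic in $\z$, and let $a,\la$ be positive integers. Suppose that
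$\Phi$ vanishes on $E\times R$, for $\kb$-subspaces with $\codim E\leq a$
and $\codim R\leq\la a$. Then $\Phi$ vanishes on $E_0\times R_0$, for
$k$-subspaces with $\codim E_0\leq10a$ and $\codim R_0\leq10\la a$.
\end{lem}

\begin{proof}
Let $q$ be a non-singular quadratic form over $k$ in more than $20\la a$
variables. Consider the quintic form
$$
\Psi=\sum_{j=1}^{\la}q(\w_j)\Phi(\e_j,\z)
$$
in the independent variables
$\w_1,\ldots,\w_\la,\e_1,\ldots,\e_\la,\z$. It vanishes when $\z\in R$ and
every $\e_j\in E$, which is a subspace of codimension at most $2\la a$.
By \cite[Theorem A]{KP} it vanishes on a $k$-subspace $\Lambda$ of
codimension at most $10\la a$.

Let $R_0=\Lambda\cap V$, and let $\Lambda'$ be the intersection of $\Lambda$
with the space $(k^n)^\la$ of the variables $\e_1,\ldots,\e_\la$. These have
codimension at most $10\la a$ in $V$ and $(k^n)^\la$ respectively. Since
$\Lambda'$ is contained in the product of its $\la$ projections, there is an
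index $j$ for which the $j$th projection $E_0$ has codimension at most
$10a$. Moreover, $q$ cannot vanish on a subspace of codimension at most
$10\la a$. Hence $\Lambda$ contains a vector, supported on the block $\w_j$,
for which $q(\w_j)\neq0$. Given $\e\in E_0$ and $\z\in R_0$, add this vector
to $\z$ and to an element of $\Lambda'$ with $\e_j=\e$. The sum lies in
$\Lambda$, and the value of $\Psi$ there is $q(\w_j)\Phi(\e,\z)$. Thus
$\Phi(\e,\z)=0$.
\end{proof}

We will repeatedly use a standard observation about Galois conjugates,
which appears in \cite{BL}, for example. Let $M$ be a $k$-vector space and
let $\xi\in\ov M$. The conjugates of $\xi$ span $\ov{M_1}$, for some
$k$-subspace $M_1\subset M$, and $\dim M_1$ of them form a basis. In
particular, if $\xi\notin\ov{M'}$ for a $k$-subspace $M'$, then some element
of $M\setminus M'$ is a $\kb$-linear combination of at most $\dim M$
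conjugates of $\xi$.

\begin{proof}[Proof of Proposition \ref{p:proj}]
For a subspace $V\subset k^n$ let $W_V$ be the space of forms in $W$ that
vanish on $V$. For a subspace $U\subset W_V$ let
$$
\mathcal{P}(V,U):=\mathrm{span}\{\partial_\e C|_V:\ \e\in k^n,\ C\in U\},
$$
which is a space of quadratic forms on $V$. If $V$ is replaced by a
smaller subspace, then $W_V$ cannot decrease and $\dim\mathcal{P}(V,U)$
cannot increase. For $C\in\ov{W_V}$ we put
$$
E(C):=\{\e\in\kb^n:\ \rk(\partial_\e C|_{\ov V})\leq T\}.
$$
We begin with $V=V_0$ and $U=0$, and carry out the following three
operations, in any order, for as long as one of them is available.

\smallskip
(A) \emph{Suppose that some $C\in\ov W\setminus\ov{W_V}$ has
$\rk(C|_{\ov V})\leq T$.}
By Lemma \ref{l:tangent}(i), each conjugate of $C$ vanishes on a subspace
of $\ov V$ of codimension at most $T$. Hence some $C_0\in W\setminus W_V$
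vanishes on a subspace of $\ov V$ of codimension at most $rT$. By
\cite[Theorem A]{KP} it vanishes on a $k$-subspace of $V$ of codimension at
most $3rT$. We replace $V$ by this subspace, which increases $\dim W_V$.

\smallskip
(B) \emph{Suppose that some $C\in\ov{W_V}\setminus\ov U$ has
$\codim E(C)<2r$.}
Choose $C_0\in W_V\setminus U$ which is a combination of at most $r$
conjugates of $C$. We apply Lemma \ref{l:tangent}(ii) to each of these
conjugates and intersect the resulting subspaces. This shows that
$\partial_\e C_0(\z)$ vanishes on a product $E\times R\subset\kb^n\times\ov V$,
with $\codim E\leq2r^2$ and $\codim R\leq rT$. Lemma \ref{l:descent}, with
$a=2r^2$ and $\la=50r^3$, shows that it vanishes on $E_0\times R_0$, for
$k$-subspaces with
$$
\codim E_0\leq20r^2,\quad \codim R_0\leq10rT.
$$
We replace $V$ by $R_0$ and $U$ by $U+kC_0$. The forms
$\partial_\e C_0|_{R_0}$ depend only on $\e$ modulo $E_0$. Thus $\dim U$
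increases by $1$, and $\dim\mathcal{P}(V,U)$ increases by at most $20r^2$.

\smallskip
(C) \emph{Suppose that some non-zero $q\in\ov{\mathcal{P}(V,U)}$ has
$\rk q\leq T$.}
The conjugates of $q$ span a space defined over $k$, of dimension $j\geq1$
say. The common radical of this space is defined over $k$. It is the
intersection of the radicals of $j$ conjugates of $q$, and so it has
codimension at most $jT$ in $V$. We replace $V$ by this radical, which
lowers $\dim\mathcal{P}(V,U)$ by at least $j$.

\smallskip
Each of (A) and (B) can occur at most $r$ times. The space
$\mathcal{P}(V,U)$ is zero at the outset, and its dimension increases only
under (B). Hence the integers $j$ arising in (C) have sum at most $20r^3$.
The process therefore terminates, and at that point
$$
\dim V_0/V\leq3r^2T+10r^2T+20r^3T\leq33r^3T.
$$

For the final pair $(V,U)$, let $B$ be the Zariski closure of the union of
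the sets $E(C)$ with $C\in\ov{W_V}\setminus\ov U$. It is stable under the
Galois group. It is also invariant under translation by $V$, since
$\partial_\e C|_{\ov V}=0$ whenever $\e\in\ov V$ and $C\in\ov{W_V}$. As (B) is
not available, each of these sets $E(C)$ has codimension at least $2r$.
They form an algebraic family, parametrised by an open subset of a
projective space of dimension at most $r-1$. Thus $B$ is empty or has
codimension at least $r+1$.

Finally, let $\e\notin B$ and $C\in\ov W$. For $\z\in\ov V$ we have
$$
C(\e+\z)=C(\z)+\partial_\e C(\z)+(\text{terms of degree at most $1$ in $\z$}).
$$
If $C\notin\ov{W_V}$ then the leading form is $C|_{\ov V}$, which has rank
greater than $T$ since (A) is not available. If
$C\in\ov{W_V}\setminus\ov U$ then it is $\partial_\e C|_{\ov V}$, which has
rank greater than $T$ since $\e\notin E(C)$. If $C\in\ov U$ then
$\partial_\e C|_{\ov V}$ belongs to $\ov{\mathcal{P}(V,U)}$, and it is either
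zero or of rank greater than $T$, since (C) is not available. This proves
the proposition.
\end{proof}

\section{Proof of Proposition \ref{p:main}}\label{s:final}

We may suppose that $x_1$ does not vanish identically on $X$. Apply
Proposition \ref{p:proj} to the space $W$ spanned by the cubic forms
$x_1^{3-\deg F_i}F_i$, taking $V_0$ to be the hyperplane $x_1=0$. Choose
coordinates $(\y,\z)$ over $k$ in which $y_1=x_1$ and $V$ is given by
$\y=\ma{0}$. Then
$$
m\leq1+33r^3T=1+3300r^7\leq3500r^7.
$$
Since $B$ is invariant under $V$, we have $B=\pi^{-1}(B')$ for a closed
subset $B'\subset\A^m$. Now $\widehat X$ is a component of a variety
defined by $r$ equations, so it has codimension at most $r$ and is not
contained in $B$. It follows that $Y\not\subset B'$.

For $\y\in Y(\kb)$ let $\mathcal{L}_\y$ be the span of the polynomials
$F_i(\y,\z)$ over the field $k(\y)$, and let $Z_\y\subset\A^N$ be the
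scheme that it defines. Let $t$ be the largest value of
$\dim\mathcal{L}_\y$. After renumbering the $F_i$, we can find a smooth
dense open subset $Y^\circ\subset Y$, defined over $k$, such that every
$\y\in Y^\circ(\kb)$ has the following properties:
\begin{itemize}
\item $y_1\neq0$ and $\y\notin B'$;
\item $\y\in\pi(\widehat X(\kb))$;
\item $F_1(\y,\z),\ldots,F_t(\y,\z)$ form a basis of $\mathcal{L}_\y$.
\end{itemize}
On the fibre over such a point $x_1$ is a non-zero constant. Hence
$\mathcal{L}_\y$ is spanned by the restrictions of the forms in $W$, and it
is regular by Proposition \ref{p:proj}. Moreover $Z_\y$ is non-empty.
Proposition \ref{p:fibre}, applied over the number field $k(\y)$, shows
that $Z_\y$ is geometrically integral of dimension $N-t$.

We must check that these varieties are the fibres of $\widehat X$, which
is only one component of the zero locus. Let
$\mathcal{Z}\subset Y^\circ\times\A^N$ be the scheme $F_1=\cdots=F_t=0$.
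Its fibres are the $Z_\y$, and all of $F_1,\ldots,F_r$ vanish at its
points. Each geometric component of $\mathcal{Z}$ has dimension at least
$\dim Y+N-t$. It must therefore dominate $Y^\circ$, with general fibre of
dimension $N-t$, and this fibre is the whole of $Z_\y$ since $Z_\y$ is
irreducible. Hence $\mathcal{Z}$ is geometrically irreducible. Its closure
in $\A^n$ contains $\widehat X$ and lies in the zero locus of
$F_1,\ldots,F_r$, of which $\widehat X$ is a component. We conclude that
$\mathcal{Z}$ and $\widehat X\cap\pi^{-1}(Y^\circ)$ coincide as sets.

Let $X^\circ\subset\mathcal{Z}$ be the open subscheme on which the matrix
$(\partial F_i/\partial z_j)$, for $i\leq t$ and $j\leq N$, has rank $t$.
It is smooth over $Y^\circ$, and therefore smooth over $k$. In particular
it is reduced, so that it is an open subvariety of $\widehat X$. Its fibre
over $\y$ is $(Z_\y)_{\sm}$, which is non-empty of dimension $N-t$. This
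gives part (i) of Proposition \ref{p:main}. Part (ii) follows on applying
Proposition \ref{p:fibre} to $\mathcal{L}_\y$ for $\y\in Y^\circ(k)$, and
the proof is complete.

\end{document}
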